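\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Invariants of points in projective space]
{Generators and Relations for the Invariants of Points in Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the ring of invariants of $n$ weighted points in $\PP^{r-1}$.
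For points on a line, Kempe showed that this ring is generated in degree one,
and Howard, Millson, Snowden and Vakil found the relations.
For $r\geq 3$ Kempe's theorem is false, and the known degree bound grows
with $n$. We prove that the ring is always generated in degree at most $2r^3$.
We then prove that, with finitely many exceptions for each $r$, it is
generated in degree one and its relations are generated by quadrics and cubics.
For $r\geq 3$ the cubics cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a complex vector space of dimension $r\geq 2$, and put $E=V^*$ and
$G=\SL(V)$. The ring $T=\C[V^n]$ is graded by $\N^n$, with
$T_a=\bigotimes_i\Sym^{a_i}E$. A \emph{weight} is a vector $w=(w_1,\dots,w_n)$
of positive integers whose sum $|w|$ is divisible by $r$. The ring
$$
R(w)=\bigoplus_{m\geq 0}T_{mw}^G,
$$
graded by $m$, is the homogeneous coordinate ring of the moduli space of $n$
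points in $\PP^{r-1}$ with weight $w$ (see~\cite{DO}). The divisibility of
$|w|$ only normalizes the grading. The part of degree $m$ is spanned by the
products of brackets $[i_1\cdots i_r]=\det(v_{i_1},\dots,v_{i_r})$ in which the
index $i$ occurs $mw_i$ times. The fundamental theorems of invariant theory give
generators and relations for $T^G$. It is an old problem to do the same for
the subring $R(w)$.

For $r=2$ this problem has been solved. Kempe proved in 1894 that $R(w)$ is
generated in degree one (see~\cite{Kempe}). Howard, Millson, Snowden and Vakil
showed in~\cite{HMSV1} that the relations are generated in degree at most four.
In~\cite{HMSV2} they showed that quadrics suffice, except for six points of
weight one.

For $r\geq 3$ much less is known. Kempe's theorem already fails for six points
in the plane. Howard proved that the invariants of degree one have no base
points (see~\cite{Howard}). Howard and McAllister deduced that $R(w)$ is
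generated in degree at most its Krull dimension, which is about $(r-1)n$
(see~\cite{HM}). They also found that the Gelfand--Tsetlin degenerations of
such rings can have generators of exponential degree. As far as we know, no
bound independent of $n$ has been available, even for the plane.

\begin{theorem}\label{theo1}
For all $n$ and $w$, the ring $R(w)$ is generated in degree at most $2r^3$.
If $|w|\geq 2r^2$, then it is generated in degree at most $r^2$.
\end{theorem}

A bound that holds for all weights must grow with $r$
(Example~\ref{ex1}). However, this is caused by weights with small sum only.

\begin{theorem}\label{theo2}
For every $r$ there is a constant $n_0$ such that the following statements
hold for all $n$ and all weights $w$ with $|w|\geq n_0$.
\begin{enumerate}
\item[(a)] The ring $R(w)$ is generated in degree one.
\item[(b)] The kernel of $\Sym R(w)_1\to R(w)$ is generated by quadrics and
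cubics.
\item[(c)] If $r\geq 3$ and $w=(1,\dots,1)$, then this kernel is not generated
by quadrics.
\end{enumerate}
\end{theorem}

For given $r$ this excludes finitely many pairs $(n,w)$. Our proof does not
give a value for $n_0$.

We follow the plan that Derksen used in~\cite{Derksen} to bound the relations
among the invariants of a finite group (see~\cite{CS} for higher syzygies).
He regards the syzygies of the generators as covariants. These are generated in
low degree, because every polynomial of high degree lies in the ideal spanned by
the invariants. In our situation the quotient of $T$ by the ideal spanned by
$R(w)_1$ has infinite length. The substitute is Theorem~\ref{cov}: each
\emph{fixed} type of covariant lies in that ideal from some degree on, and this
degree does not depend on $n$. In Section~\ref{sec4} we build the module of
syzygies from covariants of bounded type, and so bound the degrees of the
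relations. Finitely many degrees are left. Section~\ref{sec5} treats them one
at a time, for large $n$, by reduction to edge colorings of bipartite graphs.

Our argument covers the first syzygies only, but we expect the same uniformity
in the whole resolution.

\begin{conjecture}
The degrees occurring in $\operatorname{Tor}_i^{\Sym R(w)_1}(R(w),\C)$ are
bounded in terms of $r$ and $i$.
\end{conjecture}

\section{Examples}
\begin{example}\label{ex1}
Let $n=2r$ and $R=R(1,\dots,1)$. For $r=3$ the moduli space is a double cover of
$\PP^4$, and $R$ needs a generator of degree two (see~\cite{DO}). We show that
$R$ is not generated in degree $\leq m$ if $k:=4m+1\leq r$.

For $m$-dimensional subspaces $\Lambda_1,\dots,\Lambda_n\subset\C^{2m}$, let
$f_\Lambda\in R_m$ be the determinant of the map
$\bigoplus_i\Lambda_i\to V\otimes\C^{2m}$ which sends $u\in\Lambda_i$ to
$v_i\otimes u$. Coordinate subspaces give all products of brackets, so the
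$f_\Lambda$ with general $\Lambda$ span $R_m$. Let $v_1,\dots,v_r$ be a basis
and substitute $v_{r+j}=v_j+\sum_{i\neq j}x_{ij}v_i$. For $f\in R$, let
$\partial f$ be the alternating sum, over all orderings $i_1,\dots,i_k$ of
$1,\dots,k$, of the coefficient of $x_{i_1i_2}x_{i_2i_3}\cdots x_{i_ki_1}$ in
$f$. In a monomial of $f$, each index occurs as often in first as in second
position. Therefore $\partial(ff')=f(0)\partial f'+f'(0)\partial f$.

Let $P_i$ be the projection onto $\Lambda_{r+i}$ along $\Lambda_i$. Up to a
common factor, the coefficients just mentioned are
$\operatorname{tr}(P_{i_1}\cdots P_{i_k})$ when $f=f_\Lambda$. By the
Amitsur--Levitzki theorem $\partial$ vanishes on $R_m$, and likewise in lower
degrees. But $\partial\neq 0$. Indeed, put $x_{ii}=1$ and let $\sigma$ be a
cyclic permutation of $1,\dots,k$. Each $x_{ij}$ is a bracket, up to a constant,
and $[r+1\cdots 2r]^{r-2}\prod_{i=1}^r x_{i\sigma(i)}$ is an element of
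$R_{r-1}$ on which $\partial$ is nonzero.
\end{example}

\begin{example}\label{ex2}
Consider the twelve Latin squares of order three. If one column is kept fixed,
then the other two can only be exchanged. Hence the squares
$$
\begin{matrix}1&2&3\\2&3&1\\3&1&2\end{matrix}
\qquad\qquad\text{and}\qquad\qquad
\begin{matrix}1&2&3\\3&1&2\\2&3&1\end{matrix}
$$
are not joined by a chain of Latin squares in which each step changes two
columns. This is the source of the cubics in Theorem~\ref{theo2}(c).
\end{example}

\section{A degree bound for covariants}\label{sec3}
In this section and the next, $n=rb$, $\one=(1,\dots,1)$ and $R=R(\one)$.
Let $Q$ be a polynomial representation of $\GL(E)$, homogeneous of degree $p$,
and let $e\in\N^n$. We call
$$
N=\bigoplus_tN_t,\qquad N_t=(Q\otimes T_{t\one-e})^G,
$$
a \emph{module of covariants} of rank $r$ and size $h=p+|e|$.

\begin{theorem}\label{cov}
If $b\geq 2r$ and $t\geq r^2+h$, then $N_{t+1}=R_1N_t$.
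\end{theorem}

This is also true, and obvious, for $r=1$. Put $a=t\one-e$ and $A=(p+|a|)/r$.
We may assume that $A$ is an integer, since otherwise $N=0$. We will express the
cokernel of multiplication as a local cohomology group. Then we estimate it one
stratum at a time by comparing weights, a method we take from~\cite{Teleman}.

Let $F$ be a second copy of $E$, let $Y=\Hom(F,E)$, and let $Z\subset Y$ be the
set of singular maps. Truncating the Koszul complex of the universal map
$\phi$ gives a complex $C_i$ on $Y$ with
$$
\textstyle\bigwedge^{j+1}F\otimes\Sym^{a_i-j}E\otimes\mathcal O_Y
$$
in cohomological degree $-j$, for $j\geq 0$. On $Y\setminus Z$ it resolves
$\Sym^{a_i+1}E\otimes\mathcal O$. The complex
$C(t)=Q\otimes C_1\otimes\cdots\otimes C_n$ is $\GL(F)\times\GL(E)$-equivariant,
and multiplication gives a map $R_1\otimes C(t)\to C(t+1)$. A superscript $\circ$
will denote the $G$-invariants on which $\GL(F)$ acts by $(\det F)^b$.

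Since $\C[Y]=\Sym(F\otimes E^*)$, a section of $C(t)$ has degree at least $n$
in $F$. Equality holds only for the constant sections of the term of degree $0$.
So $\Gamma(Y,C(t))^\circ=R_1\otimes N_t$. On the affine variety $Y\setminus Z$ the
only cohomology is $H^0(Y\setminus Z,C(t))^\circ=(\det\phi)^bN_{t+1}$, and
restriction is multiplication. We obtain an exact sequence
\begin{equation}\label{eq1}
0\to H^0_Z(C(t))^\circ\to R_1\otimes N_t\to N_{t+1}\to H^1_Z(C(t))^\circ\to 0.
\end{equation}

For $1\leq c\leq r$ put $s=r-c$. Let $\Gr_c$ be the Grassmannian with
tautological sequence $0\to E'\to E\to E''\to 0$, where $E''$ has rank $c$. Let
$\mathcal I_m$ be the kernel of $\Sym^mE\to\Sym^mE''$, and write $\Sch_\lambda$
for Schur functors. A \emph{layer} consists of $c$, a subset
$\Sigma\subseteq\{1,\dots,n\}$, a vector $j\in\N^\Sigma$, a partition $\nu$, and
a partition $\pi$ with at most $s$ parts, each at most $c$. We require that
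\begin{equation}\label{eq2}
\delta:=|\Sigma|-cb=|\pi|+|\nu|+c^2-|j|.
\end{equation}
To a layer we attach the bundle
\begin{multline*}
\mathcal E_t=Q\otimes\Sch_\nu E''\otimes(\det E'')^c\otimes
\Sch_\pi E'\otimes(\det E')^{-b}\\
\otimes\bigotimes_{i\in\Sigma}\Sym^{a_i-j_i}E''\otimes
\bigotimes_{i\notin\Sigma}\mathcal I_{a_i+1}
\end{multline*}
and the groups $L^k_t=H^{k+|\nu|-\delta}(\Gr_c,\mathcal E_t)^G$.

\begin{lemma}\label{layers}
The groups $H^\bullet_Z(C(t))^\circ$ are obtained from the groups $L^\bullet_t$
of the layers by extensions (that is, long exact sequences), direct sums and
direct limits. All of these are compatible with multiplication by $R_1$.
\end{lemma}
\begin{proof}
The set $Z$ is the union of the orbits $O_c$ of maps of corank $c$. So we may
replace $H_Z^\bullet$ by cohomology with supports in one locally closed set $O_c$.
On $O_c$ we have the bundles $F'=\ker\phi$, $F''=F/F'$,
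$E'=\operatorname{im}\phi$ and $E''=E/E'$. The normal bundle is
$\mathcal N=F'^*\otimes E''$. The only nonzero local cohomology sheaf of
$\mathcal O_Y$ along $O_c$ is in degree $c^2$. It has an increasing exhaustive
filtration whose quotients $\Sym^v\mathcal N\otimes\det\mathcal N$ are direct sums
of bundles
\begin{equation}\label{eq3}
\Sch_\nu F'^*\otimes(\det F')^{-c}\otimes\Sch_\nu E''\otimes(\det E'')^c.
\end{equation}
The restriction of $C_i$ to $O_c$ has cohomology
$\bigwedge^{j+1}F'\otimes\Sym^{a_i-j}E''$ in degree $-j<0$. In degree $0$ its
cohomology is an extension of $\mathcal I_{a_i+1}$ by
$F'\otimes\Sym^{a_i}E''$. We are thus reduced to the groups
$H^{k-c^2+|j|}(O_c,\mathcal P)^\circ$, where $\mathcal P$ is the tensor product of
\eqref{eq3} with
$$
Q\otimes\bigotimes_{i\in\Sigma}
\bigl(\textstyle\bigwedge^{j_i+1}F'\otimes\Sym^{a_i-j_i}E''\bigr)
\otimes\displaystyle\bigotimes_{i\notin\Sigma}\mathcal I_{a_i+1}.
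$$

Now $O_c$ is the bundle of isomorphisms $F''\to E'$ over the product of a
Grassmannian of $F$ and $\Gr_c$. The projection is affine, and the direct image
of the structure sheaf is $\bigoplus_\rho\Sch_\rho F''\otimes\Sch_\rho E'^*$, summed
over all dominant $\rho\in\mathbb Z^s$. We apply the K\"unneth formula and Bott's
theorem (see~\cite[Section 4.1]{Weyman}). On the first Grassmannian, the irreducible
bundles whose cohomology is $(\det F)^b$ are the summands
$(\det F)^b\otimes\Sch_{\pi'}F'\otimes\Sch_\pi F''^*$ of
$(\det F)^b\otimes\Omega^{|\pi|}$. Here $\pi'$ is the transpose of $\pi$, and the
cohomology lies in degree $|\pi|$. For such a summand
$\Sch_\rho E'^*=\Sch_\pi E'\otimes(\det E')^{-b}$, and comparing degrees in $F'$
gives~\eqref{eq2}. What remains is a sum of copies of the cohomology of
$\mathcal E_t$ in degree $k-c^2+|j|-|\pi|=k+|\nu|-\delta$. Every step is natural
with respect to multiplication in the rings $\Sym E$.
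\end{proof}

\begin{lemma}\label{vanish}
Suppose that $b\geq 2r$, $t\geq r^2+h$ and $k\geq 0$. If $L^k_t\neq 0$, then
$k=|\nu|=\delta=0$.
\end{lemma}
\begin{proof}
Each $\mathcal I_{a_i+1}$ has a left resolution by the bundles
$\bigwedge^{l+1}E'\otimes\Sym^{a_i-l}E$. Hence
$$
\bigl(H^q(\Gr_c,\Sch_\alpha E''\otimes\Sch_\beta E')\otimes Q'\bigr)^G\neq 0
\quad\text{for some } q\geq k+|\nu|-\delta.
$$
Here $Q'$ is a polynomial representation of $\GL(E)$, and the total degree in $E$
is $rA$. From~\eqref{eq2} we get
\begin{equation}\label{eq4}
|\alpha|=\sum_{i\in\Sigma}a_i+\delta-|\pi|\geq ctb+(t+1)\delta-cs-|e|.
\end{equation}
Each of the $sb-\delta$ exterior powers of $E'$ adds at most $1$ to $\beta_1$, so
$$
\beta_1\leq (s-1)b+c-\delta.
$$
By Bott's theorem, $H^q$ is a module $\Sch_\gamma E$. The sequence
$(\gamma_i-i)$ is the decreasing rearrangement of $((\alpha,\beta)_i-i)$, and
$q$ is the number of inversions. Since $\Sch_\gamma E\otimes Q'$ contains
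$(\det E)^A$ and $Q'$ is polynomial, we have
\begin{equation}\label{eq5}
\alpha_1\leq\gamma_1\leq A\leq tb+p/r.
\end{equation}
Let $u$ be the number of entries of $\alpha$ which are smaller than $\beta_1$
(and $u=0$ if $s=0$). Only these entries of $\alpha$ take part in inversions, so
$q\leq us$. Moreover $|\alpha|\leq(c-u)A+u\beta_1$. Together with~\eqref{eq4}
this gives
\begin{equation}\label{eq6}
utb+(t+1+u)\delta\leq cs+h+u\bigl((s-1)b+c\bigr).
\end{equation}

Assume that $u\geq 1$. We substitute $\delta\geq-q\geq-us$ in~\eqref{eq6} and
divide by $u$. The result is
$$
t(b-s)\leq(s-1)b+2cs+r+h.
$$
We have $b-s>b/2$, $s\leq r-1$ and $2cs+r\leq(r+2)b/4$. It follows that
$t<\frac52r-3+h<r^2+h$, a contradiction.

So $u=q=0$, and $\delta\geq k+|\nu|$. Now~\eqref{eq6} reads
$(t+1)\delta\leq cs+h$, which forces $\delta\leq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cov}]
By the two lemmas, the last term of~\eqref{eq1} is zero.
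\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
Take $|w|$ vectors, divide them into groups of sizes $w_i$, and set the vectors
in each group equal. Since $G$ is reductive, this gives a surjection of graded rings
\begin{equation}\label{eq7}
R(\one)\to R(w),\qquad \one\in\N^{|w|}.
\end{equation}
So we may assume that $w=\one$. If $n\geq 2r^2$ we apply Theorem~\ref{cov} with
$N=R$. Otherwise the bound of~\cite{HM} shows that $R$ is generated in degree at
most $\dim R\leq(r-1)n+1\leq 2r^3$.
\end{proof}

\section{A degree bound for the relations}\label{sec4}
Let $M_t$ be the kernel of $R_1\otimes R_t\to R_{t+1}$. As in~\cite{Derksen}, the
relations will be controlled by the generators of the $R$-module
$M=\bigoplus_tM_t$.

\begin{theorem}\label{syz}
If $b\geq 2r$ and $t\geq 2r^3$, then $M_{t+1}=R_1M_t$.
\end{theorem}
\begin{proof}
Take $Q=\C$ and $e=0$, so that $M_t=H^0_Z(C(t))^\circ$. The groups $L^1_t$ and
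$L^1_{t+1}$ vanish for all layers. Therefore the sequences of Lemma~\ref{layers}
are right exact in degree $0$, and it suffices to prove $L^0_{t+1}=R_1L^0_t$ for
each layer. By Lemma~\ref{vanish} we may assume that $\nu=0$, $|\Sigma|=cb$ and
$|j|=c^2+|\pi|$. Then $L^0_t=H^0(\Gr_c,\mathcal E_t)^G$. If $c=r$, then $L^0$ is a
module of covariants of size $r^2$, and Theorem~\ref{cov} applies. Suppose that $c<r$.

The bundle
$$
\mathcal F_t=(\det E'')^c\otimes\bigotimes_{i\in\Sigma}\Sym^{t-j_i}E''
$$
has degree $ctb-|\pi|$ in $E''$. The group $L^0_t$ does not change if we replace
every $\mathcal I_{t+1}$ by $\Sym^{t+1}E$. Indeed, the quotient bundle embeds in a
sum of bundles with an extra factor $\Sym^{t+1}E''$. These have $|\alpha|>ctb$, so
by~\eqref{eq5} they have no invariant sections.

Again by~\eqref{eq5}, a summand $\Sch_\alpha E''$ of $\mathcal F_t$ contributes only
if $\alpha=(tb-\kappa_c,\dots,tb-\kappa_1)$ for a partition $\kappa$ of $|\pi|$.
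By the Borel--Weil theorem,
$$
L^0_t=\bigoplus_\kappa N'_t\otimes N''_t.
$$
Here $N'_t$ is the multiplicity space of $\Sch_\alpha E''$ in $\mathcal F_t$, and
$N''_t$ is the space of highest weight vectors in
$\bigotimes_{i\notin\Sigma}\Sym^{t+1}E$ of weight
$$
\lambda=\bigl((t+1)b-\pi_s,\dots,(t+1)b-\pi_1,\kappa_1,\dots,\kappa_c\bigr).
$$

Let $R'$ be the ring of invariants of the $cb$ points indexed by $\Sigma$, in
rank $c$. Let $R''$ be that of the other $sb$ points, in rank $s$. The elements of
$R_1$ act on $L^0$ after restricting the vectors $v_i$, $i\in\Sigma$, to the
subspace $E''^*\subset V$. A bracket with exactly $c$ indices in $\Sigma$ then
becomes a $c$-bracket times an $s$-bracket. Hence every element of
$R'_1\otimes R''_1$ acts as some element of $R_1$. It remains to show that
$N'_{t+1}=R'_1N'_t$ and $N''_{t+1}=R''_1N''_t$.

We have
$N'_t=(\Sch_\kappa\C^c\otimes\bigotimes_{i\in\Sigma}\Sym^{t-j_i}\C^c)^{\SL_c}$.
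This is a module of covariants of rank $c$ and size $2|\pi|+c^2\leq r^2$.

The space $N''_t$ is spanned by products of minors of the matrix
$(v_i)_{i\notin\Sigma}$. There is one minor for each column of $\lambda$, and a
column of length $l$ uses the first $l$ rows of the matrix. The ring $R''$ acts by
multiplication with minors of size $s$. The columns longer than $s$ give a factor
of some multidegree $e'$, with $|e'|=s\kappa_1+|\kappa|$. The other columns give a
highest weight vector for $\GL_s$, that is, an element of
$$
\Bigl(\Sch_\pi\C^s\otimes\bigotimes_{i\notin\Sigma}\Sym^{t+1-e'_i}\C^s\Bigr)^{\SL_s}.
$$
So, up to a shift by one, $N''$ is a quotient of a direct sum of modules of
covariants of rank $s$ and size at most $(s+2)cs\leq r^3$. Since $t\geq r^2+r^3$,
Theorem~\ref{cov} applies to all these modules and to $N'$.
\end{proof}

\section{Generators and relations of a fixed degree}\label{sec5}
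Fix $m\geq 2$ and $w_0\in\{0,2\}$, with $w_0=0$ if $m=2$. Let $R$ be the ring of
one point of weight $w_0$ and $n$ points of weight one. A point of weight $0$ is
simply left out. For $I\subseteq[m]=\{1,\dots,m\}$, multiplying the factors in $I$
gives a map
$$
\mu_I:R_1^{\otimes m}\to R_{|I|}\otimes R_1^{\otimes(m-|I|)}.
$$

\begin{proposition}\label{fixed}
For $n\gg 0$ the map $\mu_{[m]}$ is surjective. If $m\geq 3$, then its kernel is
$\sum_{|I|=3}\ker\mu_I$.
\end{proposition}

We will use Schur--Weyl duality to collect all $n$ in one finitely generated
module, as in~\cite{Snowden}. Two lemmas are needed. For the first, consider a
bipartite multigraph whose degrees are divisible by $m$. Call a coloring of its
edges with $m$ colors \emph{balanced} if at each vertex all colors occur equally
often.

\begin{lemma}\label{color}
Balanced colorings exist. If $m\geq 3$, then any two are joined by a chain of
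balanced colorings in which each step changes only three color classes.
\end{lemma}
\begin{proof}
If all degrees equal $m$, the first statement is K\"onig's theorem. The second is
a theorem of Asratian and Mirumian~\cite{AM}. It also follows from the fact that
toric ideals of flow polytopes are generated in degree at most three
(see~\cite{DJ}). In general we split each vertex of degree $md$ into $d$ vertices
of degree $m$. This can be done so that two given balanced colorings stay
balanced. Indeed, the pairs of colors at the vertex form a $d$-regular bipartite
multigraph, which is a union of $d$ perfect matchings.
\end{proof}

Let $U$ be a vector space and $z\in V^{\otimes k}\otimes U$, where $k\geq 2$. We
write $g^{(l)}$ for the action of $g\in\End V$ on the $l$-th factor. We call $z$
\emph{symmetric} if it is fixed by the symmetric group $\mathfrak S_k$, and
\emph{concise} if $g^{(1)}z=0$ implies $g=0$. For symmetric $z$ put
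$$
\mathcal Z=\{g\in\End V\mid g^{(1)}z=\cdots=g^{(k)}z\}.
$$
This is Harrison's center (see~\cite{Harrison}). The extraction of a root in the next
lemma is the argument of~\cite{BS}.

\begin{lemma}\label{center}
Let $z$ be symmetric and concise. If $k\geq 3$, then $\mathcal Z$ is a commutative
algebra. For any $k\geq 2$, if $g_l\in\GL(V)$ and $(g_1,\dots,g_k)z$ is symmetric,
then $g_l=gt_l$ with $g\in\GL(V)$, $t_l\in\mathcal Z$ and $t_1\cdots t_k=1$. In
particular $(g_1,\dots,g_k)z=(g,\dots,g)z$.
\end{lemma}
\begin{proof}
A polynomial in an element of $\mathcal Z$ lies in $\mathcal Z$. For
$x,y\in\mathcal Z$ we have $(xy)^{(1)}z=(yx)^{(2)}z$. If $k\geq 3$, then also
$(xy)^{(1)}z=x^{(1)}y^{(3)}z=(xy)^{(2)}z$. This proves the first claim.

Put $h_l=g_1^{-1}g_l$. The tensor $(1,h_2,\dots,h_k)z$ is fixed by the transposition
$(1\,l)$, which says that $h_l\in\mathcal Z$. Choose a $k$-th root $x$ of
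$h_2\cdots h_k$ which is a polynomial in this product. Then take $g=g_1x$ and
$t_l=x^{-1}h_l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fixed}]
Let $\dim U=r^m$ and $W=V^{\otimes m}\otimes U$. The group
$$
\Gamma=\{(g_1,\dots,g_m)\in\GL(V)^m\mid\textstyle\prod_l\det g_l=1\}
$$
acts on $W$. Let $W_I$ and $\Gamma_I$ be the fixed points of $\mathfrak S_I$. Put
\begin{align*}
\Theta&=(\Sym^{w_0}E)^{\otimes m}, & B&=(\Theta\otimes\C[W])^\Gamma,\\
\Theta_I&=\Sym^{w_0|I|}E\otimes(\Sym^{w_0}E)^{\otimes(m-|I|)}, &
B_I&=(\Theta_I\otimes\C[W_I])^{\Gamma_I}.
\end{align*}
The group $\Gamma_I$ is generated by copies of $G$ and by scalars. So the part of
$B_I$ of degree $n$ is zero unless $r$ divides $n+w_0$, and then it is
$$
\bigl(R_{|I|}\otimes R_1^{\otimes(m-|I|)}\otimes(U^*)^{\otimes n}\bigr)_{\mathfrak S_n}.
$$
The natural map $B\to B_I$ is induced by $\mu_I$. Let $K_I$ be its kernel. The functor
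$(-\otimes(U^*)^{\otimes n})_{\mathfrak S_n}$ is exact. Because
$\dim U=\dim E^{\otimes m}$, it kills no constituent of
$(E^{\otimes m})^{\otimes n}$. Therefore it suffices to show that
\begin{equation}\label{eq8}
\operatorname{coker}(B\to B_{[m]})\qquad\text{and, for $m\geq 3$,}\qquad
K_{[m]}\Big/\sum_{|I|=3}K_I
\end{equation}
have finite dimension.

We use a theorem of Luna~\cite{Luna2}, for the subgroup $\mathfrak S_I$ of
$\Gamma\rtimes\mathfrak S_I$. It says that $W_I/\!/\Gamma_I\to W/\!/\Gamma$ is finite,
and that a point of $W_I$ has a closed $\Gamma_I$-orbit if and only if it has a closed
$\Gamma$-orbit. So the modules~\eqref{eq8} are finitely generated over $\C[W]^\Gamma$.
We must show that they vanish at each point $y\in W/\!/\Gamma$ other than the origin.

Let $\Gamma z$ be the closed orbit over $y$. Then $z$ is concise in each factor, since
otherwise a one-parameter subgroup of $G$ would move it to $0$. If $\Gamma z$ misses
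$W_I$, then $B_I$ and $B_{[m]}$ vanish at $y$, and $K_I=B$ at $y$. So we may assume
that $\Gamma z$ meets every $W_I$ with $|I|\leq 3$. For each $l>1$ there is then an
$h_l\in\GL(V)$ such that $h_l^{(l)}z$ is fixed by $(1\,l)$. The tensor
$(1,h_2,\dots,h_m)z$ is symmetric, and a scalar multiple of it lies in $\Gamma z$. So we
may take $z$ symmetric. By Lemma~\ref{center}, applied to the factors in $I$, the orbit
$\Gamma_Iz$ is the only closed $\Gamma_I$-orbit in $W_I$ over $y$.

The stabilizer $H$ of $z$ in $\Gamma$ is reductive. Put $H_I=H\cap\Gamma_I$ and
$H_0=H_{[m]}$. Choose an $H\rtimes\mathfrak S_m$-stable complement $X\subseteq W$ of the
tangent space to $\Gamma z$. Then $X\cap W_I$ is a complement in $W_I$ of the tangent space
to $\Gamma_Iz$. By the slice theorem~\cite{Luna1}, restriction to $z+X$ identifies the
completion of $B\to B_I$ at $y$ with the completion at the origin of
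$$
(\Theta\otimes\C[X])^H\to(\Theta_I\otimes\C[X\cap W_I])^{H_I}.
$$
This system of maps is a direct summand of the system
\begin{equation}\label{eq9}
(\Theta\otimes\C[W])^H\to(\Theta_I\otimes\C[W_I])^{H_I}.
\end{equation}
So it is enough to prove the two assertions of the proposition for the
maps~\eqref{eq9}.

Suppose that $m\geq 3$. Lemma~\ref{center} shows that $H=H_0D$, where
$$
D=\{(t_1,\dots,t_m)\in\mathcal Z^m\mid t_1\cdots t_m=1\}.
$$
The group $D$ is normal in $H$, hence reductive, so $\mathcal Z$ has no nilpotents. Thus
$\mathcal Z$ is spanned by the projections of a decomposition $V=\bigoplus_\tau V_\tau$.
Taking $H_0$-invariants is exact. We may therefore replace $H$ by $D$, and $H_I$ by
$D\cap\Gamma_I$.

Choose a basis of $E$ adapted to the decomposition, and a basis of $U^*$. A monomial of
$\Theta\otimes\C[W]$ is an array with $m$ columns, whose entries are basis vectors of
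$E$. Each variable of $\C[W]$ gives a row, labeled by a basis vector of $U^*$. The factor
in $\Theta$ gives one more row, with $w_0$ entries in each column. The map to
$\Theta_I\otimes\C[W_I]$ sends monomials to monomials. It forgets how the entries of a row
are distributed among the columns in $I$.

Form a bipartite multigraph whose vertices are the rows and the indices $\tau$. Each entry
gives an edge from its row to the index $\tau$ of the summand containing it. Color this
edge by the column of the entry. The monomial is $D$-invariant exactly when the coloring is
balanced. A monomial of $\Theta_{[m]}\otimes\C[W_{[m]}]$ is invariant under $D\cap H_0$
exactly when all degrees of its graph are divisible by $m$. The kernels are spanned by
differences of monomials, so both assertions follow from Lemma~\ref{color}.

Finally suppose that $m=2$. The following argument is close to the one used
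in~\cite{Serman} for orthogonal bundles. Let $\mathcal A$ be the set of $x\in\End V$ for
which there is an $x^*$ with $x^{(1)}z=(x^*)^{(2)}z$. This is an algebra with the
anti-involution $*$. The stabilizer of $z$ in $\GL(V)^2$ consists of the pairs
$(x,(x^*)^{-1})$ with $x\in\mathcal A^\times$. Some homogeneous invariant of positive degree
is nonzero at $z$, so the character $\det g_1\det g_2$ has finite order on this connected
group. Hence the stabilizer equals $H$, and $\mathcal A$ is semisimple.

It follows that $H_0=\{x\mid xx^*=1\}$ is a product of general linear, orthogonal and
symplectic groups which spans $\mathcal A$. The space $V$ is a sum of their standard
representations and duals. By the first fundamental theorem, $\C[W_{[2]}]^{H_0}$ is spanned
by complete contractions of symmetric tensors along $H_0$-invariant bilinear forms. Such a
form satisfies $\langle xv,v'\rangle=\langle v,x^*v'\rangle$ for $x\in H_0$, hence for all
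$x\in\mathcal A$. So it is an $H$-invariant pairing between the two factors $V$. A complete
contraction is a product of cycles. Using the symmetry of the tensors, we orient each cycle
so that every pairing joins a first factor to a second factor. The contraction then extends
to an $H$-invariant on $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Let $R=R(\one)$, with $n=|w|$ large. By Theorem~\ref{theo1} it is generated in degree at most
$r^2$. By Proposition~\ref{fixed} it needs no generators of degree $2,\dots,r^2$. Now (a)
follows from~\eqref{eq7}.

Let $J$ be the kernel of $\Sym R_1\to R$. The space $J_m/R_1J_{m-1}$ is a quotient of
$M_{m-1}/R_1M_{m-2}$. This is the surjection of~\cite[Proposition 7]{Derksen}, and it can also
be read off from the Koszul complex. By Theorem~\ref{syz}, $J$ is generated in degree at most
$2r^3+1$. By Proposition~\ref{fixed} it needs no generators of degree $4,\dots,2r^3+1$.

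The kernel of $T_{m\one}\to T_{mw}$ is spanned by multiples of the $2\times2$ minors of the
pairs $(v_i,v_j)$ which are set equal. So the kernel of~\eqref{eq7} is a sum of ideals
$\mathfrak a^{ij}$ with $R/\mathfrak a^{ij}\cong R(2,1,\dots,1)$. Each $\mathfrak a^{ij}$ is the
image of a module of covariants of size $4$, with $Q=\bigwedge^2E$. By Theorem~\ref{cov} it is
generated in degree at most $r^2+4$. By Proposition~\ref{fixed} with $w_0=2$, it is generated
in degree at most three. This proves (b). We have used the proposition only for finitely many
$m$, bounded in terms of $r$, so $n_0$ depends only on $r$.

For (c) we return to the previous proof, with $m=3$ and $w_0=0$. We have
$J_3/R_1J_2=\ker\mu_{[3]}/\sum_{|I|=2}\ker\mu_I$. So we must show that the module
$\overline K=K_{[3]}/\sum_{|I|=2}K_I$ is nonzero in all large degrees divisible by $r$. Choose
bases $(v_i)$ of $V$ and $(u_i)$ of $U$, and let
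$$
z=\sum_{i=1}^r v_i\otimes v_i\otimes v_i\otimes u_i.
$$
Its orbit is closed by the Kempf--Ness criterion. Its stabilizer is the torus $D$, and the
$V_\tau$ are the lines $\C v_i$. We can choose the slice $X$ to contain
$V^{\otimes 3}\otimes\langle u_{r+1},u_{r+2},u_{r+3}\rangle$ as a stable direct summand. The
two squares of Example~\ref{ex2} are $D$-invariant monomials on this summand, and they agree
on symmetric tensors. By that example their difference is nonzero in the completion of
$\overline K$ at $z$. So some homogeneous $\xi\in\overline K$ is nonzero after localization at
$z$. Contracting the components along $u_1,\dots,u_r$ with three copies of the determinant
gives an invariant $f$ of degree $r$ with $f(z)\neq0$. Then $f^k\xi\neq0$ for all $k$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} A.~S.~Asratian, A.~N.~Mirumian, \emph{Transformations of edge colorings of a
bipartite multigraph and their applications}, Soviet Math. Dokl. \textbf{43} (1991).
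\bibitem{BS} G.~R.~Belitskii, V.~V.~Sergeichuk, \emph{Congruence of multilinear forms},
Linear Algebra Appl. \textbf{418} (2006).
\bibitem{CS} M.~Chardin, P.~Symonds, \emph{Degree bounds on homology and a conjecture of
Derksen}, Compos. Math. \textbf{152} (2016), arXiv:1410.0150.
\bibitem{Derksen} H.~Derksen, \emph{Degree bounds for syzygies of invariants},
Adv. Math. \textbf{185} (2004), arXiv:math/0205174.
\bibitem{DO} I.~Dolgachev, D.~Ortland, \emph{Point sets in projective spaces and theta
functions}, Ast\'erisque \textbf{165} (1988).
\bibitem{DJ} M.~Domokos, D.~Jo\'o, \emph{On the equations and classification of toric quiver
varieties}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{146} (2016).
\bibitem{Harrison} D.~K.~Harrison, \emph{A Grothendieck ring of higher degree forms},
J. Algebra \textbf{35} (1975).
\bibitem{Howard} B.~Howard, \emph{Matroids and geometric invariant theory of torus actions on
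flag spaces}, J. Algebra \textbf{312} (2007).
\bibitem{HM} B.~Howard, T.~McAllister, \emph{Degree bounds for type A weight rings and
Gelfand--Tsetlin semigroups}, J. Algebraic Combin. \textbf{34} (2011).
\bibitem{HMSV1} B.~Howard, J.~Millson, A.~Snowden, R.~Vakil, \emph{The equations for the moduli
space of $n$ points on the line}, Duke Math. J. \textbf{146} (2009).
\bibitem{HMSV2} B.~Howard, J.~Millson, A.~Snowden, R.~Vakil, \emph{The ideal of relations for
the ring of invariants of $n$ points on the line}, J. Eur. Math. Soc. \textbf{14} (2012).
\bibitem{Kempe} A.~B.~Kempe, \emph{On regular difference terms},
Proc. London Math. Soc. \textbf{25} (1894).
\bibitem{Luna1} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).
\bibitem{Luna2} D.~Luna, \emph{Adh\'erences d'orbite et invariants},
Invent. Math. \textbf{29} (1975).
\bibitem{Serman} O.~Serman, \emph{Moduli spaces of orthogonal and symplectic bundles over an
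algebraic curve}, Compos. Math. \textbf{144} (2008).
\bibitem{Snowden} A.~Snowden, \emph{Syzygies of Segre embeddings and $\Delta$-modules},
Duke Math. J. \textbf{162} (2013).
\bibitem{Teleman} C.~Teleman, \emph{The quantization conjecture revisited},
Ann. of Math. \textbf{152} (2000).
\bibitem{Weyman} J.~Weyman, \emph{Cohomology of Vector Bundles and Syzygies},
Cambridge University Press, 2003.
\end{thebibliography}
\end{document}
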